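\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Sharp estimates for convex and straight phases]{Sharp $L^p$ estimates for oscillatory integral operators with convex and straight phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the restriction conjecture for the paraboloid in $\R^n$ implies $L^p$ bounds in the optimal range $p>\frac{2n}{n-1}$ for every H\"ormander type operator satisfying the convex and straight conditions. Together with OpenAI's recent proof of the restriction conjecture, this settles the convex case of a conjecture of Gao, Li and Wang in every dimension. If only $k$ principal curvatures have the same sign, we obtain the range $p>2+\frac2k$. We also show that the restriction conjecture for the paraboloid implies the reverse square function estimate and is equivalent to the Bochner--Riesz conjecture. Applications to multipliers and to the fractional Schr\"odinger equation are given.
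\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$ and $d=n-1$. Consider a smooth real phase $\phi$ on $B^n_1(0)\times B^{d}_1(0)$ and a smooth amplitude $a$ with compact support in this set. The Carleson--Sj\"olin conditions are as follows.
\begin{itemize}
\item[H1)] The matrix $\partial^2_{\xi x}\phi$ has rank $d$ everywhere.
\item[H2)] Let $G(x,\xi)$ be the unit vector in the direction of $\bigwedge_{j=1}^{d}\partial_{\xi_j}\partial_x\phi(x,\xi)$. Then
\[
\mathcal H(x,\xi_0):=\partial^2_{\xi\xi}\langle\partial_x\phi(x,\xi),G(x,\xi_0)\rangle|_{\xi=\xi_0}
\]
is nonsingular on $\supp a$.
\end{itemize}
Under these conditions
\[
T^\lambda f(x):=\int_{B^d_1(0)}e^{i\phi^\lambda(x,\xi)}a(x/\lambda,\xi)f(\xi)\,d\xi,\qquad \phi^\lambda(x,\xi):=\lambda\phi(x/\lambda,\xi),\quad\lambda\geq1,
\]
is called a H\"ormander type operator. H\"ormander \cite{Hor} asked whether
\begin{equation}\label{eq:main}
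\|T^\lambda f\|_{L^p(\R^n)}\lesssim_{p,\phi,a}\|f\|_{L^p(B^d_1(0))}
\end{equation}
holds for all $p>\frac{2n}{n-1}$, and proved this for $n=2$. For $n\geq3$ the answer is negative \cite{Bou2}, and the range valid for all phases was found by Stein \cite{Stein} and Bourgain--Guth \cite{BG}. Lee \cite{Lee} obtained a larger range under the \emph{convex condition}
\begin{itemize}
\item[H3)] $\mathcal H$ is positive definite on $\supp a$.
\end{itemize}
The optimal range under H3), determined by Guth--Hickman--Iliopoulou \cite{GHI}, still stops short of $\frac{2n}{n-1}$, because wave packets may follow curves that crowd near a submanifold. To exclude this, Gao--Li--Wang \cite{GLW} introduced the \emph{straight condition}
\begin{itemize}
\item[H4)] $G(x,\xi)$ does not depend on $x$.
\end{itemize}
They made the following conjecture and proved a partial result.

\begin{conjecture}[\cite{GLW}]\label{conj}
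If a H\"ormander type operator satisfies {\rm H4)}, then \eqref{eq:main} holds for all $p>\frac{2n}{n-1}$.
\end{conjecture}

\begin{theorem}[\cite{GLW}]\label{thm:GLW}
Let $n\geq3$. Under {\rm H1)--H4)}, the estimate \eqref{eq:main} holds with an additional factor $C_\eps\lambda^\eps$ for
\[
p>\min_{2\leq k\leq n-1}\max\Big\{2+\frac4{2n-k},\ 2+\frac{6}{2(n-1)+(k-1)\prod_{i=k}^{n-1}\frac{2i}{2i+1}}\Big\}.
\]
\end{theorem}

This exponent is $2+\frac{2.596\ldots}n+O(n^{-2})$. Guo--Wang--Zhang \cite{GWZ} lowered the constant to $2.5921$, assuming only Bourgain's condition in place of H4). More is known for particular phases: see Wang--Wu \cite{WW} and X.~Wang \cite{XW} for extension operators, and Gao--Wu--Xi \cite{GWX} for distance functions of constant curvature. The most important particular case is the extension operator of the paraboloid in $\R^{k+1}$,
\[
E_kf(y,t):=\int_{B^k_1(0)}e^{i(y\cdot\xi-t|\xi|^2/2)}f(\xi)\,d\xi .
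\]
Put $p(k):=2+\frac2k$, so that $p(d)=\frac{2n}{n-1}$. The restriction conjecture for this surface is the statement
\begin{equation}\tag{$\mathrm R_k$}
\|E_kf\|_{L^p(\R^{k+1})}\lesssim_p\|f\|_{L^p(B_1^k(0))}\quad\text{for all }p>p(k).
\end{equation}

\begin{theorem}[OpenAI \cite{OAI1,OAI3}]\label{thm:OAI}
The statement $(\mathrm R_k)$ holds for every $k\geq1$.
\end{theorem}

The case $k=1$ is classical. For $k=2$, the manuscripts \cite{OAI1} treat all positively curved surfaces in $\R^3$, and \cite{OAI2} proves the Bochner--Riesz conjecture there. For general $k$, the statement follows from the local smoothing estimate for the Euclidean wave equation in every dimension \cite{OAI3}; we quote it as reported in \cite[Section 1.1]{XW}. These manuscripts are recent preprints, and we have not checked their proofs. The statements just quoted concern special phases and do not cover the class in Theorem \ref{thm:GLW}. Our main result, which takes Theorem \ref{thm:OAI} as an input, covers the whole class.

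\begin{theorem}\label{thm:main}
Let $n\geq3$, and suppose that $T^\lambda$ satisfies {\rm H1)--H4)}. Then \eqref{eq:main} holds, uniformly in $\lambda\geq1$, for every $p>\frac{2n}{n-1}$. At $p=\frac{2n}{n-1}$ it holds with an additional factor $C_\eps\lambda^\eps$, for every $\eps>0$.
\end{theorem}

The range is optimal, since \eqref{eq:main} fails for the paraboloid when $p\leq\frac{2n}{n-1}$. Theorem \ref{thm:main} follows from Theorem \ref{thm:OAI} and the case $k=n-1$ of the next theorem, whose proof is independent of \cite{OAI1,OAI2,OAI3}.

\begin{theorem}\label{thm:transfer}
Let $1\leq k\leq n-1$ and assume $(\mathrm R_k)$. Suppose that $T^\lambda$ satisfies {\rm H1), H2)} and {\rm H4)}, and that at each point of $\supp a$ the matrix $\mathcal H$ has at least $k$ eigenvalues of the same sign. Then \eqref{eq:main} holds for $p>p(k)$, and it holds for $p=p(k)$ with an additional factor $C_\eps\lambda^\eps$.
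\end{theorem}

For $k>n/2$ this range is larger than the one valid for all phases of the given signature \cite{HI}; see \cite{BHR} for other recent work beyond that range. We do not settle Conjecture \ref{conj} when $\mathcal H$ is indefinite. Our argument passes through the estimate \eqref{eq:square} below, whose analogue is false for surfaces containing a line segment. Nor do we treat phases that satisfy only Bourgain's condition.

The proof also gives new implications between the classical conjectures. These, too, are independent of Theorem \ref{thm:OAI}.

\begin{theorem}\label{thm:equiv}
For each $n\geq2$ the following are equivalent:
\begin{itemize}
\item[(i)] the restriction conjecture $(\mathrm R_{d})$ for the paraboloid in $\R^n$;
\item[(ii)] Conjecture \ref{conj} for the phases satisfying {\rm H3)};
\item[(iii)] the Bochner--Riesz conjecture for the sphere in $\R^n$.
\end{itemize}
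Each of them implies, for $p=\frac{2n}{n-1}$ and $R\geq1$, the reverse square function estimate
\begin{equation}\label{eq:square}
\|E_df\|_{L^p(\R^d\times[0,R])}\lesssim_\eps R^\eps\Big\|\Big(\sum_\theta|E_d(1_\theta f)|^2\Big)^{1/2}\Big\|_{L^p(\R^d\times[0,R])},
\end{equation}
where $\theta$ runs over a grid of cubes of side $R^{-1/2}$.
\end{theorem}

The implication from (iii) to (i) is due to Tao \cite{Tao}. Carbery showed that (i) implies the Bochner--Riesz conjecture for the paraboloid \cite{Car1}, and that the reverse square function conjecture implies the restriction conjecture \cite{Car2}. As far as we know, the passage from (i) to (ii), (iii) and \eqref{eq:square} is new.

The proof of Theorem \ref{thm:transfer} has two main steps. By an argument of Rogers \cite{Rog}, $(\mathrm R_k)$ gives a local smoothing estimate for the Schr\"odinger equation with $L^p$ data. The first step shows that this estimate improves itself: on cubes whose side is the width of a wave packet, only the $L^2$ norm of the data matters. The refined Strichartz estimate of \cite{DGL,DGLZ} gains a little local integrability at a typical time, and we restart the flow at such a time repeatedly. In the second step we compare $T^\lambda f$, on each tube slightly wider than a wave packet, with a solution of a constant coefficient equation. By H4) the tubes are straight, so these solutions overlap exactly as the pieces of $T^\lambda f$ do, and the first step applies to all of them at once. Local comparison with a translation invariant operator was used for decoupling by Beltran--Hickman--Sogge \cite{BHS}, and estimates between consecutive time scales are also central in \cite{OAI1}. The last scale is handled by the Kakeya maximal function, as in C\'ordoba's classical argument.

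The paper is arranged as follows. Section \ref{sec:app} contains the applications. In Section \ref{sec:red} we normalize the phase and introduce the averages on which the induction runs. The two main steps occupy Sections \ref{sec:ls} and \ref{sec:comp}, and the proofs are completed in Section \ref{sec:end}.

\medskip
{\bf Notations.} We write $X\lesssim Y$ if $X\leq CY$, and $X\sim Y$ if also $Y\lesssim X$. An estimate containing $\eps$ is asserted for every $\eps>0$, with a constant depending on $\eps$. Points of $\R^n$ are written $x=(y,t)\in\R^d\times\R$, and $B^m_r(z)$ is the ball in $\R^m$ with center $z$ and radius $r$. The Fourier transform is $\hat h(v)=\int e^{-iv\cdot\xi}h(\xi)\,d\xi$, and $L^p_s$ is the Sobolev space of order $s$.

\section{Applications}\label{sec:app}

In this section we assume $(\mathrm R_k)$ for the relevant value of $k$; by Theorem \ref{thm:OAI} this is no restriction. The passage from straight phases to these problems comes from \cite[Section 2]{GLW}; see also \cite{GOWWZ,GOW}. We recall it briefly.

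\begin{proposition}\label{prop:disp}
Let $\chi\in C_c^\infty(\R^d)$. Let $\psi$ be real and smooth near $\supp\chi$, with nonsingular Hessian having at least $k$ eigenvalues of the same sign. Then for $p>p(k)$ and $R\geq1$,
\[
\|e^{it\psi(D)}\chi(D)g\|_{L^p(\R^d\times[-R,R])}\lesssim R^{d(\frac12-\frac1p)}\|g\|_p .
\]
\end{proposition}

\begin{proof}
By summing a geometric series, it suffices to treat $t\sim R$. We may assume that $\supp\chi$ is small. Since the kernel decays rapidly for $|y|\gg R$, we may also assume $\supp g\subset B^d_R(0)$ and $|y|\lesssim R$. By stationary phase the kernel is, up to a negligible error, a finite sum of terms $t^{-d/2-j}b_j(y/t)e^{it\Lambda(y/t)}$ with $j\geq0$. Here $b_j\in C_c^\infty$, and $\Lambda''$ equals $-(\psi'')^{-1}$ at the critical point. Write the variable of $g$ as $R\xi$ and put $(y_*,t_*)=(y/t,R/t)$. The phase becomes $R\phi$, where
\[
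\phi(y_*,t_*,\xi)=t_*^{-1}\Lambda(y_*-t_*\xi),\qquad \partial_\xi\phi=-\nabla\Lambda(y_*-t_*\xi).
\]
Thus $G$ is parallel to $(\xi,1)$, and $\mathcal H$ is a nonzero multiple of $\Lambda''$. After a partition of unity, Theorem \ref{thm:transfer} with $\lambda\sim R$ gives the bound $R^{d/2}\|g(R\,\cdot)\|_p$, as required.
\end{proof}

\subsection{Multipliers}
Let $\psi$ be as above, and let $\chi_0\in C_c^\infty(\R^n)$ be supported over the set where $\chi=1$. Define $m^\gamma(\xi,\tau)=(\tau-\psi(\xi))_+^\gamma\chi_0(\xi,\tau)$ and $\gamma(p)=\max\{n|\frac12-\frac1p|-\frac12,0\}$.

\begin{corollary}\label{cor:mult}
If $\psi''$ is definite, then $m^\gamma(D)$ is bounded on $L^p(\R^n)$ for all $1\leq p\leq\infty$ and $\gamma>\gamma(p)$. For general $k$, the same holds when $\max\{p,p'\}>p(k)$.
\end{corollary}

\begin{proof}
Apart from the bounded operator $\chi_0(D)$, the part of the multiplier on which $\tau-\psi(\xi)\sim2^{-j}$ acts by
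\[
F\mapsto2^{-j\gamma}\int2^{-j}\eta(2^{-j}s)\,e^{is\psi(D)}\chi(D)F(\cdot,t-s)\,ds,
\]
where $\eta$ is a fixed Schwartz function. For $p>p(k)$, Jensen's inequality and Proposition \ref{prop:disp} bound its norm by $C2^{j(\gamma(p)-\gamma)}$. We sum in $j$ and use duality. If $k=d$, interpolation with the $L^2$ bound $C2^{-j\gamma}$ covers the remaining exponents.
\end{proof}

\subsection{The fractional Schr\"odinger equation}

\begin{corollary}
Let $d\geq2$ and $p<\infty$. Suppose that either $\alpha>1$ and $p>2+\frac2d$, or $0<\alpha<1$ and $p>2+\frac2{d-1}$. Then
\[
\|e^{it(-\Delta)^{\alpha/2}}g\|_{L^p(\R^d\times[1,2])}\lesssim\|g\|_{L^p_s(\R^d)}\qquad\text{for }s>\alpha d\Big(\frac12-\frac1p\Big)-\frac\alpha p .
\]
\end{corollary}

For $\alpha>1$ this is the local smoothing conjecture stated in \cite{GLW}, except for the endpoint value of $s$.

\begin{proof}
The Hessian of $|\xi|^\alpha$ is nonsingular away from the origin. It has $d$ positive eigenvalues if $\alpha>1$, and $d-1$ if $\alpha<1$. Rescale the frequencies $|\xi|\sim2^j$ to $|\xi|\sim1$ and apply Proposition \ref{prop:disp} with $R\sim2^{j\alpha}$. The change of the time variable contributes $2^{-j\alpha/p}$, and we sum in $j$. The low frequency part has an integrable kernel.
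\end{proof}

\section{Reductions}\label{sec:red}

From now on we fix $k$, assume $(\mathrm R_k)$, and write
\[
p=p(k),\qquad k'=d-k,\qquad \xi=(\xi',\xi''),\ \ y=(y',y'')\in\R^k\times\R^{k'}.
\]
In the convex case $k'=0$, and all references to $\xi''$ and $y''$ can be ignored. Under the hypotheses of Theorem \ref{thm:transfer} we shall prove
\begin{equation}\label{eq:local}
\|T^\lambda f\|_{L^p(B)}\lesssim_{\eps,\phi,a}R^\eps\|f\|_p\quad\text{for every ball $B$ of radius $R\in[1,\lambda]$}.
\end{equation}

\subsection{Normalizing the phase}
By a partition of unity, we may work in a small neighborhood of one point of $\supp a$. After a rotation in $x$, H4) says that $G$ is parallel to $(\Gamma(\xi),1)$ for some smooth map $\Gamma$. Hence $\langle\partial_x\partial_{\xi_j}\phi,(\Gamma(\xi),1)\rangle=0$, and differentiation gives
\begin{equation}\label{eq:hess}
\langle\partial_x\partial_{\xi_i}\partial_{\xi_j}\phi,(\Gamma(\xi),1)\rangle=-\partial_y\partial_{\xi_j}\phi\cdot\partial_{\xi_i}\Gamma .
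\end{equation}
By H2), $\Gamma$ is a local diffeomorphism, and we take it as the new frequency variable. This changes $\mathcal H$ by a congruence, because $\mathcal H$ is a Hessian at a critical point. We now have
\begin{equation}\label{eq:straight}
(\partial_t+\xi\cdot\partial_y)\partial_\xi\phi=0 .
\end{equation}
By \eqref{eq:hess}, $\partial_y\partial_\xi\phi$ is a nonzero multiple of $\mathcal H$. In particular it is symmetric and nonsingular. Taking complex conjugates if necessary, we may assume that it has at least $k$ positive eigenvalues.

Fix $0<\delta\leq1/20$. We may assume that $R$ is large in terms of $\delta$, $\phi$ and $a$. Put
\[
K=\lfloor R^\delta\rfloor,\qquad\rho=K^{-3},\qquad\Omega_A=\{(y,t):|y|\leq A\rho R,\ |t|\leq\rho R\}.
\]
Implicit constants may depend on $\delta$, $\phi$ and $a$, but constants $C$ in exponents depend only on $n$.

\begin{definition}
A smooth real function $\Phi$ on $\Omega_{2/\delta}\times B^d_{10d\rho}(0)$ is a reduced phase if
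\begin{itemize}
\item[(P1)] $(\partial_t+\xi\cdot\partial_y)\partial_\xi\Phi=0$;
\item[(P2)] $|\partial_y\partial_\xi\Phi-J|\lesssim\rho$, where $J$ is a constant diagonal matrix with diagonal entries $\pm1$, the first $k$ of which are $+1$;
\item[(P3)] $|\partial_x^\beta\partial_\xi^\alpha\Phi|\lesssim_{\alpha,\beta}R^{1-|\beta|}$ for all $\alpha$ and $\beta$.
\end{itemize}
\end{definition}

Cover $B$ by $O(\rho^{-n})$ balls of radius $c\rho R$, where $c>0$ is small. Split $f$ into $O(\rho^{-d})$ pieces supported in balls of radius $c\rho$. At the cost of a factor $K^C$ in \eqref{eq:local}, it suffices to consider one pair of such balls. We may assume that their product contains a point $(x_0,\xi_0)$ with $(x_0/\lambda,\xi_0)\in\supp a$. Choose a matrix $P$ with $\|P\|+\|P^{-1}\|\lesssim1$ and $P^T\partial_y\partial_\xi\phi(x_0/\lambda,\xi_0)P=J$, and set
\[
\Phi(y,t,\xi)=\phi^\lambda\big(x_0+(Py+t\xi_0,t),\ \xi_0+P\xi\big)-\phi^\lambda(x_0,\xi_0+P\xi).
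\]
Property (P1) follows from \eqref{eq:straight}, and (P2) and (P3) hold because $R\leq\lambda$. The subtracted term is absorbed into $f$. It remains to estimate in $L^p(\Omega_1)$ the function
\begin{equation}\label{eq:reducedop}
\int e^{i\Phi(x,\xi)}\tilde a(x,\xi)f(\xi)\,d\xi,\qquad\supp f\subset B^d_\rho(0),
\end{equation}
where the functions $\tilde a(x,\cdot)$ lie in a bounded subset of $C_c^\infty(\R^d)$.

\subsection{Averages at scale $L$}
Fix an integer $m\geq100n/\delta$. For $L\geq1$ define
\[
\omega_L(v)=L^{-d}\big(1+|v/L|^2\big)^{-m},\qquad[h]_L^2=\int_{\R^d}|\hat h(v)|^2\omega_L(v)\,dv,
\]
and, for $f$ supported in $B^d_\rho(0)$,
\[
S_Lf(x)=\big[e^{i\Phi(x,\cdot)}f\big]_L .
\]
For an extension operator, $S_Lf(y,t)$ is an $L^2$ average of the extension of $f$ over the ball $B^d_L(y)$ at time $t$.

Let $\chi\in C_c^\infty((-1,1)^d)$ satisfy $\sum_{j\in\Z^d}\chi(\cdot-j)=1$, and let $\tilde\chi\in C_c^\infty((-2,2)^d)$ equal $1$ on $[-1,1]^d$. The \emph{partition at scale $1/r$} consists of the functions $\chi_\zeta=\chi(r(\cdot-\zeta))$, $\zeta\in r^{-1}\Z^d$. We define $\tilde\chi_\zeta$ in the same way. We only use those $\zeta$ for which $\chi_\zeta f\neq0$. If $r\geq K^3$, then $\supp\tilde\chi_\zeta\subset B^d_{10d\rho}(0)$ for these $\zeta$.

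\begin{lemma}\label{lem:avg}
Let $1\leq r\leq L$, and let $\{\chi_\zeta\}$ be the partition at scale $1/r$.
\begin{itemize}
\item[(a)] $[h]_r\leq(L/r)^{d/2}[h]_L$.
\item[(b)] $[h]_L^2\sim\sum_\zeta[\chi_\zeta h]_L^2$.
\item[(c)] If $\mathcal E$ is real and $|\partial^\alpha\mathcal E|\lesssim L^{|\alpha|}$ on $\supp\tilde\chi_\zeta$ for $1\leq|\alpha|\leq m$, then $[e^{i\mathcal E}\chi_\zeta h]_L\sim[\chi_\zeta h]_L$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $\omega_r\leq(L/r)^d\omega_L$. For (b) and (c), dilate $\xi$ so that $[\,\cdot\,]_L$ becomes a multiple of the $H^{-m}$ norm. Suppose that functions $b_\zeta$ are uniformly bounded in $C^m$ and have boundedly overlapping supports. By the Leibniz rule, the map $u\mapsto(b_\zeta u)_\zeta$ is bounded from $H^m$ to $\ell^2H^m$, and $(u_\zeta)_\zeta\mapsto\sum b_\zeta u_\zeta$ is bounded from $\ell^2H^m$ to $H^m$. By duality, both statements hold for $H^{-m}$. Taking $b_\zeta=\chi_\zeta$ in the first and $b_\zeta=\tilde\chi_\zeta$ in the second gives (b). Taking the single function $e^{\pm i\mathcal E}\tilde\chi_\zeta$ gives (c).
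\end{proof}

By the duality of $H^m$ and $H^{-m}$, the modulus of \eqref{eq:reducedop} is $\lesssim S_1f(x)$. Since $\delta$ is arbitrary, \eqref{eq:local} is a consequence of the following.

\begin{proposition}\label{prop:goal}
For every reduced phase and every $f$ supported in $B^d_\rho(0)$,
\[
\|S_1f\|_{L^p(\Omega_1)}\lesssim R^{C\delta}\|f\|_p .
\]
\end{proposition}

\section{Local smoothing with locally square integrable data}\label{sec:ls}

Let $U_t=e^{it\Delta/2}$ be the Schr\"odinger group on $\R^k$. With $Q$ running over the unit lattice cubes, define the amalgam norms
\[
\|g\|_{X^{q,r}}=\Big(\sum_Q\|g\|_{L^r(Q)}^q\Big)^{1/q}.
\]
Thus $X^{q,q}=L^q$, and the norm increases with $r$. The aim of this section is the following estimate.

\begin{proposition}\label{prop:key}
If $N\geq1$ and $\supp\hat g\subset B^k_N(0)$, then
\[
\|U_tg\|_{L^p(\R^k\times[-1,1])}\lesssim N^\eps\|g\|_{X^{p,2}}.
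\]
\end{proposition}

Fix $\varphi\in C_c^\infty(B_2^k(0))$ equal to $1$ on $B_1^k(0)$, and put $U_t^N=U_t\varphi(D/N)$. For $|t|\leq2$, the kernel of $U_t^N$ is $O(N^k)$ everywhere, and it is $O_M(N^k(N|y|)^{-M})$ for $|y|\geq8N$ and every $M$. We call these the kernel bounds.

\subsection{Three linear estimates}
Interpolating $(\mathrm R_k)$ with the trivial $L^2$ bound gives
\begin{equation}\label{eq:Rlocal}
\|E_kf\|_{L^p(B^{k+1}_{N}(0))}\lesssim N^\eps\|f\|_p .
\end{equation}
The first inequality in the next lemma is the implication from restriction to local smoothing proved in \cite{Rog}. We include the short argument.

\begin{lemma}\label{lem:two}
For $N\geq1$,
\begin{align}
\|U_t^Ng\|_{L^p([-1,1];X^{p,p})}&\lesssim N^\eps\|g\|_{X^{p,p}},\label{eq:A}\\
\|U_t^Ng\|_{L^p([-1,1];X^{p,2})}&\lesssim N^\eps\|g\|_{X^{p,2}}.\label{eq:B}
\end{align}
\end{lemma}

\begin{proof}
For $|t|\leq N^{-2}$ the kernel is bounded in $L^1$. By a dyadic decomposition, parabolic rescaling and time reversal, it suffices to prove \eqref{eq:A} for $t\in[1/2,1]$. By the kernel bounds, we may assume that $\supp g\subset B^k_N(0)$ and $|y|\leq9N$. The operator $\varphi(D/N)$ has an integrable kernel that decays rapidly at scale $1/N$, so it is enough to bound $U_tg$ for $|y|\leq10N$. The explicit formula for $U_t$ gives
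\[
|U_tg(y)|=(2\pi t)^{-k/2}N^k\big|E_k[g(N\,\cdot)](-Ny/t,-N^2/t)\big| .
\]
The map $(y,t)\mapsto(-Ny/t,-N^2/t)$ has Jacobian $\sim N^{k+2}$ and takes our region into a ball of radius $O(N^2)$. Hence \eqref{eq:Rlocal} gives the bound $N^{\eps+k-(2k+2)/p}\|g\|_p=N^\eps\|g\|_p$.

For \eqref{eq:B}, write $g=\sum_{j\in\Z^k}P_jg$, where the symbols of the $P_j$ are the integer translates of one function in $C_c^\infty$. Let $w(y)=(1+|y|)^{-10k}$. Bessel's inequality for Fourier series gives $\sum_j|P_jg|^2\lesssim w*|g|^2$. In the other direction, multiply $g$ by a band-limited Schwartz function that is at least $1$ on $Q$ and use Plancherel's theorem. This gives $\int_Q|g|^2\lesssim w*\sum_j|P_jg|^2$ at every point of $Q$. Since $p\geq2$, these two inequalities imply
\[
\|g\|_{X^{p,2}}\sim\Big\|\Big(\sum_j|P_jg|^2\Big)^{1/2}\Big\|_p .
\]
The operators $P_j$ commute with $U^N_t$. So \eqref{eq:B} follows from the $\ell^2$-valued extension of \eqref{eq:A}, which holds by Khintchine's inequality.
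\end{proof}

The third estimate does not use $(\mathrm R_k)$. It is a form of the refined Strichartz estimate of \cite{DGL,DGLZ}, and we derive it from decoupling, as is done there.

\begin{lemma}\label{lem:three}
For $N\geq1$,
\begin{equation}\label{eq:C}
\|U_t^Ng\|_{L^2([-1,1];X^{2,p})}\lesssim N^\eps\|g\|_{X^{2,2}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $p_*=2+\frac4k>p$. For $0<b\leq1$, put $\Pi_b=B^k_1(0)\times[-b,b]$ and
\[
\mathcal A_b(u)=\int_{\R^k\times[-1,1]}\Big(\frac1b\int_{x+\Pi_b}|u|^{p_*}\Big)^{2/p_*}dx .
\]
Divide $[-1,1]$ into intervals of length between $b/4$ and $b/2$, and apply H\"older's inequality in $t$ on each of them. This gives
\begin{equation}\label{eq:jensen}
\|u\|^2_{L^2([-1,1];X^{2,p_*})}\lesssim\mathcal A_b(u),\qquad\mathcal A_{b'}(u)\lesssim\mathcal A_b(u)\quad\text{for }b'\leq b/2 .
\end{equation}
Let $\mathcal D(N)$ be the least constant such that $\mathcal A_{1/N}(u)\leq\mathcal D(N)\|g\|_2^2$ whenever $u=U_tg$ and $\supp\hat g\subset B^k_N(0)$. The kernel bounds give $\mathcal D(N)\lesssim N^{4k}$. By \eqref{eq:jensen}, it suffices to show that $\mathcal D(N)\lesssim N^\eps$.

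Let $N\geq4$. Split the frequencies into cubes $\tau$ of diameter $N^{1/2}$ and center $\xi_\tau$, and write $g=\sum g_\tau$ and $u=\sum u_\tau$ accordingly. After parabolic rescaling, the $\ell^2$ decoupling theorem for the paraboloid \cite{BD} states that
\[
\|u\|^2_{L^{p_*}(x+\Pi_{1/N})}\lesssim N^\eps\sum_\tau\Big(\int|u_\tau(x+x_1)|^{p_*}w_N(x_1)\,dx_1\Big)^{2/p_*},
\]
where $w_N(y,t)=(1+|y|+N|t|)^{-100(k+1)}$. By Galilean invariance, $|u_\tau(y,t)|=|v_\tau(y-t\xi_\tau,t)|$, where $v_\tau$ is a solution with frequencies in $B^k_{N^{1/2}}(0)$ and with $L^2$ norm $\|g_\tau\|_2$. Since $|\xi_\tau|\lesssim N$, this shear changes $w_N$ by at most a constant factor.

Now dominate $w_N$ by a weighted sum of indicator functions of translates of $\Pi_{1/N}$. Use the subadditivity of $s\mapsto s^{2/p_*}$ and integrate in $x$. We obtain
\[
\mathcal A_{1/N}(u)\lesssim N^\eps\sum_\tau\sup_{x_1}\mathcal A_{1/N}\big(v_\tau(\cdot+x_1)\big)\lesssim N^\eps\mathcal D(N^{1/2})\sum_\tau\|g_\tau\|_2^2,
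\]
where the last step uses \eqref{eq:jensen} with $b=N^{-1/2}$. Thus $\mathcal D(N)\lesssim N^\eps\mathcal D(N^{1/2})$. After $j$ iterations, $\mathcal D(N)\lesssim_{j,\eps}N^{2\eps+4k2^{-j}}$, and we take $j$ large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Fix a large integer $M$ and define
\[
\frac1q=\frac{M-1}{M}\cdot\frac1p+\frac1M\cdot\frac12,\qquad\frac1{r_j}=\frac jM\cdot\frac1p+\frac{M-j}M\cdot\frac12\quad(0\leq j\leq M).
\]
The spaces in \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:C} are mixed norm Lebesgue spaces, so the Riesz--Thorin theorem applies to them \cite{BP}. For $0\leq j<M$, interpolate these three estimates with the weights $\frac jM$, $\frac{M-1-j}M$ and $\frac1M$. The result is
\begin{equation}\label{eq:gain}
\|U^N_tg\|_{L^q([-1,1];X^{q,r_{j+1}})}\lesssim N^\eps\|g\|_{X^{q,r_j}} .
\end{equation}
The local exponent has increased, while the global exponent $q$ is the same for every $j$.

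Let $\supp\hat g\subset B^k_N(0)$ and $u(t)=U_tg$. Since $u(t)=U^N_{t-t_0}u(t_0)$, \eqref{eq:gain} gives
\[
\|u\|_{L^q([0,1];X^{q,r_{j+1}})}\lesssim N^\eps\|u(t_0)\|_{X^{q,r_j}}\qquad\text{for every }t_0\in[0,1].
\]
For $j=0$ we take $t_0=0$. For $j\geq1$ we take the $L^q$ norm in $t_0$. Since $r_0=2$ and $r_M=p\geq q$, the resulting $M$ inequalities combine to give
\[
\|u\|_{L^q(\R^k\times[0,1])}\leq\|u\|_{L^q([0,1];X^{q,p})}\lesssim_{M,\eps}N^{M\eps}\|g\|_{X^{q,2}} .
\]
The same holds on $[-1,0]$.

The operators $\varphi(D/N)$ are uniformly bounded on $X^{q,2}$. Applying the last estimate with $2N$ in place of $N$, we see that $U^N$ maps $X^{q,2}$ to $L^q(\R^k\times[-1,1])$ with norm $O_{M,\eps}(N^{M\eps})$. By the kernel bounds, it maps $X^{\infty,2}$ to $L^\infty$ with norm $O(N^{2k})$. It therefore maps $X^{p,2}$ to $L^p$ with norm $O_{M,\eps}(N^{M\eps+2k(1-q/p)})$. Since $q\to p$ as $M\to\infty$, we finish by choosing first $M$ large and then $\eps$ small.\qed

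\subsection{A vector-valued form}
We return to $\R^d$, with $J$ as in (P2). If $g(y)=\int e^{iy\cdot J\xi}h(\xi)\,d\xi$, we say that $g$ has frequencies in $\supp h$. We write $b(D_J)$ for the operator that multiplies $h$ by $b$. Let $W_s$ be the operator of this form with symbol $e^{-is\xi\cdot J\xi/2}$. Put $\beta_L=L^{-d}1_{[-L,L]^d}$.

\begin{corollary}\label{cor:vector}
Let $L\geq1$ and $\nu\in\R^{k'}$. If the functions $g_j\in L^2(\R^d)$ all have frequencies in $\{|\xi'|\leq1,\ |\xi''-\nu|\lesssim1/L\}$, then
\[
\int_{|s|\leq L^2}\int_{\R^d}\Big(\sum_j|W_sg_j|^2\Big)^{p/2}dy\,ds\lesssim L^{2+\eps}\int_{\R^d}\Big(\beta_L*\sum_j|g_j|^2\Big)^{p/2}dy .
\]
\end{corollary}

\begin{proof}
Rescale $y$ by $L$ and $s$ by $L^2$. Then $|s|\leq1$, $|\xi'|\leq L$, and $\xi''$ lies in a ball of radius $O(1)$. On such functions, $W_s$ is the composition of $U_s$, acting in $y'$, with a convolution in $y''$ whose kernel has $L^1$ norm $O(1)$. By Minkowski's inequality we may discard the convolution.

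Put $F=\sum_j|g_j|^2$. For fixed $y''$, apply Proposition \ref{prop:key} to $\sum_j\pm g_j(\cdot,y'')$ and average over the signs. The Khintchine--Kahane inequalities, in $\mathbb C$ and in $L^2(Q)$, give
\[
\int_{-1}^1\int_{\R^k}\Big(\sum_j|U_sg_j|^2\Big)^{p/2}dy'\,ds\lesssim L^\eps\sum_Q\Big(\int_QF(y',y'')\,dy'\Big)^{p/2}.
\]
By the localization of $\xi''$, we have $F\lesssim F*1_{[-1,1]^{k'}}*w$, where $w(y'')=(1+|y''|)^{-2d}$ and the convolutions are in $y''$. Integration in $y''$ and Young's inequality complete the proof.
\end{proof}

\section{Comparison with the translation invariant case}\label{sec:comp}

Fix a reduced phase $\Phi$. A \emph{slab of width $1/L$} is a set $\{\xi:\xi''\in\nu+[0,1/L)^{k'}\}$ with $\nu\in L^{-1}\Z^{k'}$. We write $f_\nu$ for the restriction of $f$ to it. When $k'=0$ there is only one slab, and $f_\nu=f$.

\begin{proposition}\label{prop:step}
Let $K^4\leq L\leq(\rho R)^{1/2}$ and $1\leq A\leq1/\delta$. Suppose that $f$ is supported in $B^d_\rho(0)$ and vanishes outside the union of at most $K^{k'}$ slabs of width $1/L$. Then
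\[
\|S_{L/K}f\|^p_{L^p(\Omega_A)}\lesssim R^\eps K^{k'(p-2)}\sum_\nu\|S_Lf_\nu\|^p_{L^p(\Omega_{A+1})}+R^{-10n}\|f\|_p^p .
\]
\end{proposition}

Put $r=L/K\geq K^3$ and $\sigma=K^2L$, and let $\{\chi_\zeta\}$ be the partition at scale $1/r$. Divide $[-\rho R,\rho R]$ into intervals $I$ with $L^2/2\leq|I|\leq L^2$. Fix one such $I$ and a time $t_0\in I$, and write $s=t-t_0$ for $t\in I$. Let $Z$ be a maximal $\sigma$-separated subset of $\{z\in\R^d:|z|\leq(A+\frac12)\rho R\}$. Both $\sigma$ and $\rho L^2$ are much smaller than $\rho R$, so all the points at which we evaluate $\Phi$ below lie in $\Omega_{A+1}$.

The next lemma says that $\Phi$ looks like the same quadratic phase near every one of its lines.

\begin{lemma}\label{lem:phase}
Let $z\in Z$, $t\in I$ and $|y-z-s\zeta|\leq4\sigma$. Then
\[
\mathcal E(\xi):=\Phi(y,t,\xi)-\Phi(z,t_0,\xi)-(y-z)\cdot J\xi+\tfrac s2\,\xi\cdot J\xi
\]
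satisfies $|\partial^\alpha\mathcal E|\lesssim_\alpha r^{|\alpha|}$ on $\supp\tilde\chi_\zeta$ for all $|\alpha|\geq1$.
\end{lemma}

\begin{proof}
By (P1), $(\partial_\xi\Phi)(y,t,\xi)=(\partial_\xi\Phi)(y-s\xi,t_0,\xi)$. Therefore
\[
\nabla\mathcal E(\xi)=\mathcal M(\xi)(y-z-s\xi),
\]
where
\[
\mathcal M(\xi)=\int_0^1(\partial_y\partial_\xi\Phi)\big(z+\theta(y-z-s\xi),t_0,\xi\big)\,d\theta-J .
\]
By (P2), $|\mathcal M|\lesssim K^{-3}$. By (P3) and $|s|\leq R$, every derivative of $\mathcal M$ is $O(1)$. Moreover $|s|\leq K^2r^2$, and on $\supp\tilde\chi_\zeta$ we have $|y-z-s\xi|\lesssim\sigma+L^2/r\lesssim K^3r$. Hence
\[
|\nabla\mathcal E|\lesssim r,\qquad|\nabla^2\mathcal E|\lesssim K^3r+K^{-1}r^2,\qquad|\partial^\alpha\mathcal E|\lesssim K^3r+K^2r^2\quad(|\alpha|\geq3).
\]
Since $r\geq K^3$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Normalize $\|f\|_p=1$.

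\smallskip
\emph{Step 1: the model solutions.} For $z\in Z$ and each pair $(\nu,\zeta)$ with $\chi_\zeta f_\nu\neq0$, define
\[
v_{\nu,\zeta,z}(y,s)=\int e^{i(y-z)\cdot J\xi-is\xi\cdot J\xi/2}\,e^{i\Phi(z,t_0,\xi)}\chi_\zeta(\xi)f_\nu(\xi)\,d\xi .
\]
Then $v_{\nu,\zeta,z}(\cdot,s)=W_sv_{\nu,\zeta,z}(\cdot,0)$ and $\sum_\nu|v_{\nu,\zeta,z}|\lesssim1$. The Fourier transform of the integrand at a point $y_1$ is $v_{\nu,\zeta,z}(y-Jy_1,s)$, and the weights $\omega_r,\omega_L$ are radial. So Lemmas \ref{lem:phase} and \ref{lem:avg}(c) give
\begin{align}
\big[e^{i\Phi(y,t,\cdot)}\chi_\zeta f\big]_r^2&\sim\Big(\omega_r*\Big|\sum_\nu v_{\nu,\zeta,z}(\cdot,s)\Big|^2\Big)(y)&&\text{if }|y-z-s\zeta|\leq4\sigma,\label{eq:comp1}\\
\big[e^{i\Phi(y,t_0,\cdot)}\chi_\zeta f_\nu\big]_L^2&\sim\big(\omega_L*|v_{\nu,\zeta,z}(\cdot,0)|^2\big)(y)&&\text{if }|y-z|\leq4\sigma.\label{eq:comp2}
\end{align}

\smallskip
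\emph{Step 2: localization to tubes.} Let $b_{\nu,\zeta}(\xi)=\tilde\chi\big(r(\xi'-\zeta'),L(\xi''-\nu)\big)$, which equals $1$ on $\supp(\chi_\zeta f_\nu)$. Put
\[
g_{\nu,\zeta,z}=1_{B^d_{3\sigma}(z)}\,v_{\nu,\zeta,z}(\cdot,0),\qquad u_{\nu,\zeta,z}(\cdot,s)=W_s\,b_{\nu,\zeta}(D_J)g_{\nu,\zeta,z}.
\]
On $\supp b_{\nu,\zeta}$ we have $|s|\,|\xi-\zeta|\lesssim KL$. Integration by parts therefore bounds the kernel of $W_sb_{\nu,\zeta}(D_J)$ by $C_M(1+|y-s\zeta|/(KL))^{-M}$ for every $M$. Since $\sigma=K\cdot KL$, it follows that
\[
|v_{\nu,\zeta,z}(y,s)-u_{\nu,\zeta,z}(y,s)|\lesssim R^{-100n}\qquad\text{if }|y-z-s\zeta|\leq2\sigma .
\]
Also, the integral of $\omega_r$ outside $B^d_\sigma(0)$ is $O(R^{-100n})$, by the choice of $m$.

Let $(y,t)\in\Omega_A$ with $t\in I$. For each $\zeta$ there is $z\in Z$ with $|y-z-s\zeta|\leq\sigma$. By Lemma \ref{lem:avg}(b) and \eqref{eq:comp1},
\begin{equation}\label{eq:pointwise}
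S_rf(y,t)^2\lesssim\Big(\omega_r*\sum_{\zeta,z}\Big|\sum_\nu u_{\nu,\zeta,z}(\cdot,s)\Big|^2\Big)(y)+R^{-90n}.
\end{equation}

\smallskip
\emph{Step 3: the translation invariant estimate.} Regard $u_\nu=(u_{\nu,\zeta,z})_{\zeta,z}$ as an $\ell^2$-valued function. Its frequencies satisfy $|\xi''-\nu|\lesssim1/L$, so for each $s$
\[
\Big\|\sum_\nu u_\nu(\cdot,s)\Big\|^p_{L^p(\ell^2)}\lesssim K^{k'(p-2)}\sum_\nu\|u_\nu(\cdot,s)\|^p_{L^p(\ell^2)} .
\]
To see this, insert smooth projections in $\xi''$ and interpolate between Plancherel's theorem in $L^2$ and the triangle inequality in $L^\infty$.

The kernels of the operators $b_{\nu,\zeta}(D_J)$ all have the same modulus $\kappa$, and $\|\kappa\|_1\lesssim1$. Hence
\[
\sum_{\zeta,z}|u_{\nu,\zeta,z}(\cdot,0)|^2\lesssim\kappa*F_\nu,\qquad F_\nu:=\sum_{\zeta,z}|g_{\nu,\zeta,z}|^2 .
\]
We now apply Corollary \ref{cor:vector} to each $u_\nu$, and remove $\omega_r$ and $\kappa$ by Young's inequality in $L^{p/2}$. From \eqref{eq:pointwise} we get
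\begin{equation}\label{eq:model}
\int_I\int_{|y|\leq A\rho R}(S_rf)^p\,dy\,dt\lesssim R^\eps K^{k'(p-2)}L^2\sum_\nu\int_{\R^d}(\beta_L*F_\nu)^{p/2}\,dy+R^{-80n}.
\end{equation}

\smallskip
\emph{Step 4: return to $\Phi$.} Only the points $z\in Z$ with $|y-z|\leq4\sigma$ contribute to $\beta_L*F_\nu(y)$. There are $O(1)$ of them, and there are none if $|y|>(A+1)\rho R$. Since $\beta_L\lesssim\omega_L$, \eqref{eq:comp2} and Lemma \ref{lem:avg}(b) give
\[
\beta_L*F_\nu(y)\lesssim\sum_\zeta\big[e^{i\Phi(y,t_0,\cdot)}\chi_\zeta f_\nu\big]_L^2\lesssim S_Lf_\nu(y,t_0)^2\qquad\text{for }|y|\leq(A+1)\rho R .
\]
Insert this into \eqref{eq:model}, whose left side does not depend on $t_0$. Since $|I|\sim L^2$, averaging over $t_0\in I$ and summing over $I$ proves the proposition.
\end{proof}

\section{From the two-scale inequality to linear estimates}\label{sec:end}

It is classical that \eqref{eq:Rlocal}, applied to a sum of wave packets with random signs, implies the Kakeya maximal estimate in $\R^{k+1}$; see \cite{Bou1}. We use it in the following rescaled form. Let $\{T'\}$ be tubes of radius $L$ and length $\sim L^2$ in $\R^{k+1}$, with directions $(\zeta',1)$, where the points $\zeta'\in B^k_{1/2}(0)$ are $1/L$-separated. Then
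\begin{equation}\label{eq:kakeya}
\sum_{T'}\Big(L^{-k}\int_{T'}|H|\Big)^{k+1}\lesssim L^{k+\eps}\|H\|^{k+1}_{L^{k+1}(\R^{k+1})}.
\end{equation}

\begin{lemma}\label{lem:top}
Let $L=R^{1/2}$. If $f$ is supported in $B^d_\rho(0)\cap\{|\xi''-\nu|\lesssim1/L\}$ for some $\nu$, then
\[
\|S_Lf\|^p_{L^p(\Omega_{1/\delta})}\lesssim R^\eps L^{-k'(p-2)}\|f\|_p^p .
\]
\end{lemma}

\begin{proof}
Use the partition at scale $1/L$ and write $f^\zeta=\chi_\zeta f$. By (P3), Lemma \ref{lem:avg}(c) applies to $\mathcal E(\xi)=\Phi(x,\xi)-\partial_\xi\Phi(x,\zeta)\cdot\xi$. Together with part (b), this gives
\[
S_Lf(x)^2\lesssim\sum_\zeta\int|\widehat{f^\zeta}(v)|^2\,\omega_L\big(v+\partial_\xi\Phi(x,\zeta)\big)\,dv .
\]
By (P1), $\partial_\xi\Phi(y,t,\zeta)=\partial_\xi\Phi(y-t\zeta,0,\zeta)$. By (P2), the map $y\mapsto\partial_\xi\Phi(y,0,\zeta)$ is bi-Lipschitz. So the subset of $\Omega_{1/\delta}$ on which $|v+\partial_\xi\Phi(x,\zeta)|\leq2^jL$ is covered by $O(2^{jd})$ tubes of the form
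\[
\{(y,t):|y-y_0-t\zeta|\leq L,\ |t|\leq R\}.
\]
The exponent dual to $p/2$ is $k+1$. Let $H\geq0$ with $\|H\|_{L^{k+1}(\R^n)}=1$. For each $\zeta$, choose a tube $T_\zeta$ of the above form on which the integral of $H$ is at least half of its supremum over such tubes. Summing in $j$ and using Plancherel's theorem, we get
\begin{equation}\label{eq:dual}
\int_{\Omega_{1/\delta}}(S_Lf)^2H\lesssim\sum_\zeta\|f^\zeta\|_2^2\,H_\zeta,\qquad H_\zeta:=L^{-d}\int_{T_\zeta}H .
\end{equation}

In the coordinates $(y',t)$ and $z''=y''-t\nu$, the tube $T_\zeta$ lies in the product of a tube $T'_\zeta\subset\R^{k+1}$ with direction $(\zeta',1)$ and a ball of radius $O(L)$ in $\R^{k'}$. Each value of $\zeta'$ occurs $O(1)$ times. H\"older's inequality in $z''$ and \eqref{eq:kakeya} give
\[
\sum_\zeta H_\zeta^{k+1}\lesssim L^{-k'}\int_{\R^{k'}}\sum_\zeta\Big(L^{-k}\int_{T'_\zeta}H\,dy'\,dt\Big)^{k+1}dz''\lesssim R^\eps L^{k-k'} .
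\]
Also $\|f^\zeta\|_2^2\lesssim L^{-d/(k+1)}\|f^\zeta\|_p^2$. By H\"older's inequality in $\zeta$, the right side of \eqref{eq:dual} is $\lesssim R^\eps L^{-2k'/(k+1)}\|f\|_p^2$. The lemma follows because $p/(k+1)=p-2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:goal}]
Let $j_*$ be the largest integer with $K^{2j_*}\leq\rho R$. Then $4\leq j_*\leq1/\delta$ and $K^{j_*}\geq K^{-3}R^{1/2}$. For $3\leq j\leq j_*$ define
\[
\mathcal N_j=K^{jk'(p-2)}\sum_\nu\|S_{K^j}f_\nu\|^p_{L^p(\Omega_j)},
\]
where the sum runs over the slabs of width $K^{-j}$. Lemma \ref{lem:avg}(a) and the triangle inequality give $\|S_1f\|^p_{L^p(\Omega_1)}\lesssim K^C\mathcal N_3$.

Each slab of width $K^{1-j}$ is the union of $K^{k'}$ slabs of width $K^{-j}$. Apply Proposition \ref{prop:step} to the restriction of $f$ to each of the larger slabs, with $L=K^j$ and $\eps=\delta^2$. This gives
\[
\mathcal N_{j-1}\lesssim R^{\delta^2}\mathcal N_j+\|f\|_p^p\qquad(4\leq j\leq j_*).
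\]

Finally, cut each slab of width $K^{-j_*}$ into $O(K^{3k'})$ pieces of width at most $R^{-1/2}$. Lemmas \ref{lem:avg}(a) and \ref{lem:top} show that $\mathcal N_{j_*}\lesssim K^C\|f\|_p^p$. There are at most $1/\delta$ steps, so $\|S_1f\|^p_{L^p(\Omega_1)}\lesssim K^CR^\delta\|f\|_p^p$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:transfer} and \ref{thm:main}]
We have now proved \eqref{eq:local}. The choice $R=\lambda$ gives the assertion at the exponent $p(k)$. Interpolation with the trivial $L^\infty$ bound extends \eqref{eq:local} to all larger exponents.

We then apply the $\eps$-removal lemma of \cite[Section 12]{GHI}, which adapts that of \cite{Tao} and requires only H1) and H2). It states that if \eqref{eq:local} holds for all exponents $p\geq\bar p$ and all admissible amplitudes, then \eqref{eq:main} holds for all $p>\bar p$. This proves Theorem \ref{thm:transfer}. Theorem \ref{thm:main} follows by taking $k=n-1$ and using Theorem \ref{thm:OAI}.
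\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Theorem \ref{thm:transfer} shows that (i) implies (ii). The proofs of Proposition \ref{prop:disp} and Corollary \ref{cor:mult} with $k=d$ use only (ii). After a partition of unity and rotations, $(1-|\cdot|^2)^\gamma_+$ is a sum of a smooth compactly supported function and finitely many multipliers $m^\gamma$ with $\psi''$ definite. Hence (ii) implies (iii). By \cite{Tao}, (iii) implies (i).

Assume (i), and let $L=R^{1/2}$ and $t_0\in[0,R]$. Corollary \ref{cor:vector} with $k=d$ gives
\[
\|E_df\|^p_{L^p(\R^d\times[0,R])}\lesssim R^{1+\eps}\int_{\R^d}\big(\beta_L*|E_df(\cdot,t_0)|^2\big)^{p/2}dy .
\]
As in the proof of Lemma \ref{lem:two}, Plancherel's theorem gives
\[
\beta_L*|E_df(\cdot,t_0)|^2\lesssim\omega_L*\sum_\theta|E_d(1_\theta f)(\cdot,t_0)|^2 .
\]
We apply Young's inequality and average over $t_0$ to obtain \eqref{eq:square}.
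\end{proof}

\begin{thebibliography}{99}

\bibitem{BHR} F. Ballesta-Yag\"ue, J. Hickman and H. Roy, \emph{Oscillatory integral operators of arbitrary signature: beyond the universal estimates}, arXiv:2611.26265.

\bibitem{BHS} D. Beltran, J. Hickman and C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE \textbf{13} (2020).

\bibitem{BP} A. Benedek and R. Panzone, \emph{The spaces $L^p$, with mixed norm}, Duke Math. J. \textbf{28} (1961).

\bibitem{Bou1} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. \textbf{1} (1991).

\bibitem{Bou2} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. \textbf{1} (1991).

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015).

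\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem{Car1} A. Carbery, \emph{Restriction implies Bochner--Riesz for paraboloids}, Math. Proc. Cambridge Philos. Soc. \textbf{111} (1992).

\bibitem{Car2} A. Carbery, \emph{A remark on reverse Littlewood--Paley, restriction and Kakeya}, arXiv preprint, 2015.

\bibitem{DGL} X. Du, L. Guth and X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\R^2$}, Ann. of Math. \textbf{186} (2017).

\bibitem{DGLZ} X. Du, L. Guth, X. Li and R. Zhang, \emph{Pointwise convergence of Schr\"odinger solutions and multilinear refined Strichartz estimates}, Forum Math. Sigma \textbf{6} (2018).

\bibitem{GOW} S. Gan, C. Oh and S. Wu, \emph{A note on local smoothing estimates for fractional Schr\"odinger equations}, J. Funct. Anal. \textbf{283} (2022).

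\bibitem{GLW} C. Gao, J. Li and L. Wang, \emph{A type of oscillatory integral operator and its applications}, arXiv preprint, January 2022.

\bibitem{GWX} C. Gao, S. Wu and Y. Xi, \emph{Sharp microlocal Kakeya--Nikodym estimates for eigenfunctions with applications}, arXiv:2509.01116.

\bibitem{GOWWZ} S. Guo, C. Oh, H. Wang, S. Wu and R. Zhang, \emph{The Bochner--Riesz problem: an old approach revisited}, arXiv preprint, 2021.

\bibitem{GWZ} S. Guo, H. Wang and R. Zhang, \emph{A dichotomy for H\"ormander-type oscillatory integral operators}, Invent. Math. \textbf{238} (2024).

\bibitem{GHI} L. Guth, J. Hickman and M. Iliopoulou, \emph{Sharp estimates for oscillatory integral operators via polynomial partitioning}, Acta Math. \textbf{223} (2019).

\bibitem{HI} J. Hickman and M. Iliopoulou, \emph{Sharp $L^p$ estimates for oscillatory integral operators of arbitrary signature}, arXiv:2006.01316.

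\bibitem{Hor} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973).

\bibitem{Lee} S. Lee, \emph{Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces}, J. Funct. Anal. \textbf{241} (2006).

\bibitem{OAI1} OpenAI, \emph{Elliptic capacity propagation and Fourier restriction to the sphere}, and its companion on diagonal extension estimates for positively curved surfaces, preprints, September 2026, result 077 at \url{https://github.com/openai/math}.

\bibitem{OAI2} OpenAI, \emph{Bochner--Riesz multipliers in three dimensions}, preprint, September 2026, result 078 at \url{https://github.com/openai/math}.

\bibitem{OAI3} OpenAI, manuscript on local smoothing for the Euclidean wave equation in every dimension, 2026; cited from \cite[Section 1.1]{XW}.

\bibitem{Rog} K. M. Rogers, \emph{A local smoothing estimate for the Schr\"odinger equation}, Adv. Math. \textbf{219} (2008).

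\bibitem{Stein} E. M. Stein, \emph{Oscillatory integrals in Fourier analysis}, in Beijing Lectures in Harmonic Analysis, Princeton Univ. Press, 1986.

\bibitem{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999).

\bibitem{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

\bibitem{XW} X. Wang, \emph{Restriction estimates using multilinear Kakeya}, arXiv:2610.17752.

\end{thebibliography}

\end{document}
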